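\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{nn}{}[section]

\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\sys}{sys}
\let\Im\relax
\DeclareMathOperator{\Im}{Im}
\let\Re\relax
\DeclareMathOperator{\Re}{Re}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On the equidistribution of expanding translates of singular measures on typical hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
We place an arbitrary measure of Frostman exponent $\alpha>0$ on a horocycle arc of a closed hyperbolic surface, and we expand the arc to length $T$ by the geodesic flow. For a Weil--Petersson random surface of large genus, we prove that, with probability tending to one, the translates equidistribute with error $O(T^{-\alpha/2+\eps})$, uniformly in the position of the arc. No self-similarity or Fourier decay is assumed, and the exponent $\alpha/2$ is best possible. The proof rests on a decoupling inequality for Eichler integrals of holomorphic quadratic differentials, which we derive from the poles of a Poincar\'e series. The same estimate gives nearly square-root cancellation for horocycle orbits sampled, with arbitrary bounded weights, along any given separated sequence of polynomial growth.
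\end{abstract}

\section{Introduction}

\begin{nn}\label{int1}
\textbf{Measures on expanding horocycles.}
Let $\Gamma\subset G=\PSL_2(\mathbb R)$ be a torsion-free, cocompact Fuchsian group. Then $M=\Gamma\backslash\mathbb H$ is a closed hyperbolic surface with unit tangent bundle $X=\Gamma\backslash G$. Write $u_t$, resp.\ $a_T$, for the element $z\mapsto z+t$, resp.\ $z\mapsto z/T$, of $G$. A probability measure $\nu$ on $[0,1]$, a base point $x\in X$, and a function $f$ on $X$ give rise to the averages
\begin{equation}\label{translates}
\int f(xu_ya_T)\,d\nu(y)\qquad(T\geq1).
\end{equation}
If $\nu$ is Lebesgue measure, Furstenberg's theorem \cite{Fu73} shows that \eqref{translates} tends to the mean value of $f$, uniformly in $x$. The rate was determined in \cite{Bu90} and \cite{FF03}; in the absence of small eigenvalues it is $T^{-1/2+\eps}$.

\vskip .10in
The case of singular $\nu$ arises in Diophantine approximation on fractals, see \cite{KLW04}. Results which involve a further average over $T$ were obtained for dynamically defined measures in \cite{EFS11} and \cite{SW19}. Without such an average, Khalil and Luethi \cite{KL23} treated certain self-similar measures of large dimension on the space of lattices. Datta and Jana \cite{DJ24} treated measures on the closed horocycle of the modular surface whose Fourier coefficients are small on average. In \cite{BHZ24}, B\'enard, He, and Zhang proved equidistribution with a small power saving for all non-atomic self-similar measures on the line; for self-affine measures, see \cite{Zh26}. Each of these results needs special structure of $\nu$. They leave open what can be said when only the dimension of $\nu$ is known, and what the true rate of convergence is.

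\vskip .10in
The discrete form of the problem concerns the points $xu_{t_n}$ for a sparse sequence of times $t_n$. Margulis and Shah conjectured equidistribution for every $x$ along the primes and along polynomial sequences. We refer to \cite{Ve10}, \cite{TV15}, and \cite{FFT16} for the times $n^{1+\delta}$ with small $\delta$, to \cite{SU15} and \cite{FKR24} for results towards the primes on arithmetic quotients, and to \cite{BSZ13} for sums weighted by the M\"obius function. Here again, the methods depend on the particular sequence.
\end{nn}

\begin{nn}
\textbf{Purpose of this article.}
Every surface carries measures of positive dimension whose translates do not equidistribute (Remark \ref{rem_ae}). A theorem for general $\nu$ must therefore exclude some surfaces, depending on $\nu$. We show that on typical surfaces of large genus a dimension hypothesis is all that is needed, and we determine the rate. Specifically, let $\eps>0$, and suppose that $\nu(I)\ll|I|^\alpha$ for all intervals $I$. With Weil--Petersson probability tending to one as the genus tends to infinity, we have
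\begin{equation}\label{mainbound}
\sup_{x\in X}\Bigl|\int f(xu_ya_T)\,d\nu(y)\Bigr|\ll T^{-\alpha/2+\eps}\,\|f\|_{C^{10}}
\end{equation}
for all $T\geq1$ and all $f$ of mean zero. This is Theorem \ref{thm_frostman}. It also covers almost every surface of sufficiently large systole, with the customary adjustment for small eigenvalues. If the support of $\nu$ has dimension $\alpha<1$, the exponent $\alpha/2$ cannot be increased on any surface (Remark \ref{rem_sharp}).

\vskip .10in
We deduce \eqref{mainbound} from Theorem \ref{thm_main}, which applies to arbitrary complex measures. In the same probabilistic sense, that theorem gives
$$
\sup_{x\in X}\Bigl|\sum_{n\leq N}c_nf(xu_{t_n})\Bigr|\ll N^{1/2+\eps}\,\|f\|_{C^{10}}
$$
for any given bounded weights $c_n$ and any given separated sequence $t_n$ of polynomial growth (Corollary \ref{cor_sparse}).

\vskip .10in
Notation and quoted results are collected in \S2. In \S3 we study approximate linear relations among the values of an Eichler integral, and we show that the points in such a relation must pair off at nearly every scale. In \S4 we prove that a small deformation of $M$ slides the points of a long horocycle along that horocycle, by amounts given by the Eichler integral. These two facts yield bounds for high moments over Teichm\"uller space in \S5, and the equidistribution theorems follow in \S6.
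\end{nn}

\begin{nn}
\textbf{Concluding comments.}
Our results concern almost every surface in an explicit open subset of moduli space. They say nothing about any particular surface, and so they do not decide the conjectures of Margulis and Shah for a given lattice. The required size of the genus or of the systole depends on $\eps$. It comes from a compactness argument, and we do not estimate it.

\vskip .10in
The iteration in \S5 is the rescaling argument of decoupling theory, see \cite{Wo00} and \cite{BD15}. Multiplying a one-scale inequality over the digits of a base, as we do in \S3, is the method used for Cantor sets in \cite{LW18}. The idea that many deformation parameters can force a nearly optimal exponent appears in Tsujii's work \cite{Ts08} on suspension semi-flows.
\end{nn}

\section{Background material}

\begin{nn}\label{2.1}
\textbf{Basic notation.}
We write $d$ for the hyperbolic distance on $\mathbb H$, and $\|\sigma\|$ for the Euclidean norm of a matrix $\sigma\in G$, so that $\|\sigma\|^2\asymp e^{d(i,\sigma i)}$. We have $u_ya_T=a_Tu_{Ty}$. The Lie algebra $\mathfrak g$ of $G$ is identified with the real polynomials $P(y)$ of degree at most two, viewed as vector fields on the real line. The constant polynomial $1$ generates $u_t$, and $(\Ad(\sigma)P)(\sigma y)=\sigma'(y)P(y)$. In particular,
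\begin{equation}\label{Ad}
\bigl(\Ad(u_sa_T)^{-1}P\bigr)(y)=TP(s+y/T)=TP(s)+P'(s)\,y+\frac{P''(s)}{2T}\,y^2 .
\end{equation}
The norms $\|f\|_{C^k}$ on $X$ are formed with left-invariant derivatives.

\vskip .10in
For a finite complex Borel measure $\nu$ on $\mathbb R$ and $H>0$, we put
$$
\|\nu\|_H:=\Bigl(\sum_{k\in\mathbb Z}|\nu|\bigl([kH,(k+1)H)\bigr)^2\Bigr)^{1/2}.
$$
If $\nu$ is carried by an interval of length $T\geq1$, then $|\nu|(\mathbb R)\ll T^{1/2}\|\nu\|_1$.

\vskip .10in
We fix an even Schwartz function $\chi$ whose Fourier transform $\hat\chi(\kappa)=\int\chi(s)e^{-i\kappa s}ds$ equals one on $[-1,1]$ and is supported in $[-2,2]$. We put $\chi_H(s)=H^{-1}\chi(s/H)$, and likewise for other functions. The function $\psi:=\chi-\chi_2$ has its Fourier transform supported in $1/2\leq|\kappa|\leq2$. Finally, we write
$$
(\psi*f)(x):=\int\psi(s)f(xu_s)\,ds .
$$
\end{nn}

\begin{nn}\label{2.2}
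\textbf{Horocycle averages.}
Let $\lambda_1$ be the first non-zero eigenvalue of the Laplacian on $M$, and define $\beta=\beta(M)\in(0,1/2]$ by $\beta(1-\beta)=\min(\lambda_1,1/4)$. By Burger's theorem (\cite{Bu90}, see also \cite{FF03}), every $f\in C^4(X)$ of mean zero satisfies
$$
\int_0^Hf(xu_t)\,dt\ll_{M,\eps}H^{1-\beta+\eps}\|f\|_{C^4}\qquad(x\in X,\ H\geq1).
$$
For a Schwartz function $\eta$, an integration by parts then gives
\begin{equation}\label{burger}
\int\eta(s)f(xu_{Hs})\,ds\ll_{M,\eps,\eta}H^{-\beta+\eps}\|f\|_{C^4}.
\end{equation}
\end{nn}

\begin{nn}\label{2.3}
\textbf{Separated surfaces.}
Let $\sys(M)$ be the length of a shortest closed geodesic. We call $M$ \emph{$L$-separated} if any two distinct axes in $\mathbb H$ of elements of $\Gamma$ with translation length at most $L$ are at distance greater than
$$
L\bigl(1+|\log\sys(M)|\bigr).
$$
This condition defines an open subset of moduli space, and it holds vacuously if $\sys(M)>L$.

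\vskip .10in
We use three facts about the Weil--Petersson probability measure in genus $g\to\infty$. First, the probability that $\sys(M)<\ell$ is $O(\ell^2)$ for small $\ell$, see \cite{Mi13}. Second, with probability tending to one, the primitive closed geodesics of length less than $\frac18\log g$ are simple and lie in pairwise disjoint embedded collars of width at least $\frac18\log g$, see \cite{MT22}. Third, for each $\eps>0$, the probability that $\lambda_1\geq1/4-\eps$ tends to one, see \cite{AM25}. Consequently, for fixed $L$ and $\eps$,
\begin{equation}\label{WP}
\lim_{g\to\infty}\mathbb P_g^{\mathrm{WP}}\bigl(M\text{ is $L$-separated and }\beta(M)\geq1/2-\eps\bigr)=1 .
\end{equation}
\end{nn}

\begin{nn}\label{2.4}
\textbf{Eichler integrals and deformations.}
For $\phi$ holomorphic on $\mathbb H$, let $(\phi|\sigma)(z)=\phi(\sigma z)\sigma'(z)^2$ and $\|\phi\|=\sup|\phi(z)|\Im(z)^2$. This norm is invariant under $G$. If it is finite, the \emph{Eichler integral} of $\phi$ is
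$$
V_\phi(y):=\Re\int_i^y\phi(z)(z-y)^2\,dz\qquad(y\in\mathbb R),
$$
taken along the line segment. For $y\in[0,1]$ the integrand is $O(\|\phi\|)$. Hence $V_\phi(y)\ll\|\phi\|$, and $V_{\phi_n}(y_n)\to V_\phi(y)$ whenever $y_n\to y$ and $\phi_n\to\phi$ locally uniformly with bounded norms. If $\sigma(z)=y_0+rz$ with $r>0$, a change of variables gives
\begin{equation}\label{Vscale}
V_\phi(\sigma y)=r\,V_{\phi|\sigma}(y)+\Re\int_i^{\sigma i}\phi(z)(z-\sigma y)^2\,dz,
\end{equation}
and the last term is a polynomial in $y$ of degree at most two. We denote by $Q(\Gamma)$ the space of all $\phi$ with $\phi|\gamma=\phi$ for every $\gamma\in\Gamma$, regarded as a real vector space.

\vskip .10in
By a \emph{chart} we mean an open ball $\Omega\subset\mathbb R^{6g-6}$ together with a smooth family of marked Fuchsian groups $\Gamma_\theta$, defined near $\overline\Omega$, which gives local coordinates on Teichm\"uller space. Lebesgue measure on $\Omega$ has the same null sets as the Weil--Petersson measure. Let $\theta\in\Omega$, let $h$ lie in a fixed compact subset of $G$, and put $\Gamma=h^{-1}\Gamma_\theta h$. For $\gamma\in\Gamma$, let $\gamma^\xi$ be the corresponding element of $h^{-1}\Gamma_{\theta+\xi}h$, and let
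$$
c_\xi(\gamma):=\frac{d}{ds}\Big|_{s=0}\gamma^{s\xi}\gamma^{-1}\in\mathfrak g .
$$
Then $c_\xi(\gamma\gamma')=c_\xi(\gamma)+\Ad(\gamma)c_\xi(\gamma')$, and $\xi\mapsto c_\xi$ induces an isomorphism onto $H^1(\Gamma,\mathfrak g)$, see \cite{We64}. By the Eichler--Shimura theorem (\cite{Sh71}, Chapter 8), the real parts of the periods define an isomorphism from $Q(\Gamma)$ onto the same space. Thus there are a linear isomorphism $\xi\mapsto\phi_\xi$ onto $Q(\Gamma)$ and a linear map $\xi\mapsto P_\xi\in\mathfrak g$ such that
\begin{equation}\label{ES}
c_\xi(\gamma)(y)=\Re\int_i^{\gamma i}\phi_\xi(z)(z-y)^2\,dz+P_\xi(y)-\bigl(\Ad(\gamma)P_\xi\bigr)(y).
\end{equation}
Uniformly in $\theta$ and $h$, we have
\begin{equation}\label{ESbounds}
\|\phi_\xi\|\asymp|\xi|,\qquad |P_\xi|\ll|\xi| .
\end{equation}
Indeed, if this failed, we could normalize $|\xi|+\|\phi_\xi\|+|P_\xi|=1$ and pass to a limit by Montel's theorem. The result would be a non-zero solution $(\xi,\phi,P)$ of \eqref{ES} with $\xi=0$ or $\phi=0$. This is excluded by the two isomorphisms and by the absence of non-zero $\Gamma$-invariant vectors in $\mathfrak g$.
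\end{nn}

\section{The resonances of an Eichler integral}

In this section, we bound the number of approximate linear relations among the functionals $\phi\mapsto V_\phi(y)$ on $Q(\Gamma)$. We fix an even integer $p\geq2$ and an integer $b\geq3$, and we put $N=p+3p^2$.

\begin{definition}
Let $\sigma_1,\dots,\sigma_N\in G$ and $y_1,\dots,y_N\in[0,1]$. For each pair $j,k$, choose $\gamma\in\Gamma$ which minimizes $d(\sigma_ji,\gamma\sigma_ki)$, the choice depending only on $\sigma_j$ and $\sigma_k$, and put $\tau_{jk}=\sigma_j^{-1}\gamma\sigma_k$. We write $k\to j$ if
$$
|\tau_{jk}y_k-y_j|\leq1/b\qquad\text{and}\qquad\tau_{jk}'(y_k)\leq5p .
$$
In particular, $j\to j$. Two distinct indices $k,l\leq p$ are \emph{partners} if $k\to l$ and $l\to k$. A point $z\in\mathbb H$ is \emph{$L_0$-thick} if $d(z,\gamma z)\geq L_0$ for all $\gamma\in\Gamma\setminus\{1\}$.
\end{definition}

\begin{lemma}\label{lem_cancel}
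There are $L_0\geq2$ and $\delta_0>0$, depending only on $p$ and $b$, with the following property. Let $\kappa_1,\dots,\kappa_N\in[-4,4]$ satisfy $1/2\leq|\kappa_k|\leq2$ for $k\leq p$, and suppose that
\begin{equation}\label{relation}
\Bigl|\sum_{k=1}^N\kappa_kV_{\phi|\sigma_k}(y_k)\Bigr|\leq\delta_0\|\phi\|\qquad\text{for all }\phi\in Q(\Gamma).
\end{equation}
If $j\leq p$ and $\sigma_ji$ is $L_0$-thick, then one of the following holds:
\begin{enumerate}
\item[(i)] $|\tau_{jk}y_k-y_j|\leq1/b$ for some $k>p$;
\item[(ii)] $k\to j$ for some $k\leq p$ which has a partner.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose not, and take a sequence of counterexamples, with varying groups $\Gamma$, along which $L_0\to\infty$ and $\delta_0\to0$. We may assume that $j=1$ and, after conjugation, that $\sigma_1=1$. Since $\phi|\gamma\sigma=\phi|\sigma$ for $\gamma\in\Gamma$, we may replace each $\sigma_k$ by $\tau_{1k}$, keeping all the $\tau_{kl}$. Then $d(\sigma_ki,\Gamma i)=d(\sigma_ki,i)$. We pass to a subsequence along which all $y_k$ and $\kappa_k$ converge, $\sigma_k$ converges in $G$ for $k$ in some set $\mathcal B$, and $d(\sigma_ki,i)\to\infty$ for $k\notin\mathcal B$. For $k,l\in\mathcal B$, the element $\gamma$ in the definition of $\tau_{kl}$ moves $i$ by a bounded distance. It is therefore eventually trivial, so that $\tau_{kl}=\sigma_k^{-1}\sigma_l$.

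\vskip .10in
Fix $\omega$ in the lower half-plane, put $K_\omega(z)=(z-\omega)^{-4}$, and form the Poincar\'e series
$$
\phi=\sum_{\gamma\in\Gamma}K_\omega|\gamma\in Q(\Gamma).
$$
We have $|K_\omega(z)|\Im(z)^2=(4\Im\omega)^{-2}\cosh\bigl(d(z,\bar\omega)/2\bigr)^{-4}$. The orbit $\Gamma\bar\omega$ is eventually $1$-separated, so it has $O(e^r)$ points in any ball of radius $r$. The orbit points at distance at least $r$ from $z$ thus contribute $O_\omega(e^{-r})$ to $|\phi(z)|\Im(z)^2$. It follows that $\|\phi\|$ stays bounded, that $\phi\to K_\omega$ locally uniformly, and that $\phi|\sigma_k\to0$ locally uniformly for $k\notin\mathcal B$. From now on, $y_k$, $\kappa_k$, and $\sigma_k$ denote the limits. Applying \eqref{relation} to $\phi$ and to $i\phi$, we obtain
\begin{equation}\label{limitrel}
\sum_{k\in\mathcal B}\kappa_k\int_i^{y_k}(K_\omega|\sigma_k)(z)(z-y_k)^2\,dz=0 .
\end{equation}

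If $\sigma$ has bottom row $(c,d)$, then $K_\omega|\sigma=q^{-4}$, where $q(z)=(\sigma z-\omega)(cz+d)$ is a polynomial of degree at most one in each of $z$ and $\omega$. Direct integration gives
$$
\int_i^yq(z)^{-4}(z-y)^2\,dz=\frac{(y-i)^3}{3\,q(y)\,q(i)^3}.
$$
This is a rational function of $\omega$. If $\sigma y=\infty$, it has no real pole. Otherwise its only real pole is $\omega=\sigma y$, with residue $1/(3\sigma'(y))$. Let $\mathcal C$ be the set of $k\in\mathcal B$ with $\sigma_ky_k=y_1$, and put $r_k=\kappa_k/\sigma_k'(y_k)$. Taking the residue of \eqref{limitrel} at $\omega=y_1$, we find
$$
\sum_{k\in\mathcal C}r_k=0,\qquad\text{where }1\in\mathcal C\text{ and }r_1\neq0 .
$$

If $\mathcal C$ contains an index $k>p$, then (i) holds far out in the sequence. Otherwise, choose distinct $k,l\in\mathcal C$ for which $|r_k|$ is largest and $|r_l|$ is second largest. Then $|r_l|\geq|r_k|/p$. For all $m,n\in\mathcal C$, we have in the limit
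$$
\tau_{mn}y_n=y_m,\qquad\tau_{mn}'(y_n)=\frac{\kappa_nr_m}{\kappa_mr_n}\leq4\,\frac{|r_m|}{|r_n|}.
$$
The conditions $k\to1$, $k\to l$, and $l\to k$ thus hold with strict inequalities, so (ii) holds far out in the sequence. In both cases we have a contradiction.
\end{proof}

An \emph{interval of level $s$} is one of the form $[kb^{-s},(k+1)b^{-s})\subset[0,1)$. Its \emph{children} are the $b$ intervals of level $s+1$ which it contains. For such an interval $I$, let $\sigma_I\in G$ be the increasing affine map which takes $[0,1)$ onto $I$.

\begin{definition}
A tuple $(y_1,\dots,y_p)\in[0,1)^p$ is \emph{$\delta$-resonant} if there are real numbers $\kappa_j$ with $1/2\leq|\kappa_j|\leq2$ such that
$$
\Bigl|\sum_{j=1}^p\kappa_jV_\phi(y_j)\Bigr|\leq\delta\|\phi\|\qquad\text{for all }\phi\in Q(\Gamma).
$$
A tuple of intervals is $\delta$-resonant if its product contains a $\delta$-resonant tuple of points.

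An interval $I$ is \emph{thin} if $\sigma_Ii$ is not $L_0$-thick. In that case, we fix a non-trivial element of $\Gamma$ which moves $\sigma_Ii$ by less than $L_0$, and we denote its axis by $A_I$. An interval $J$ is \emph{wild} if it is a child of a thin interval $I$ and both endpoints of $A_I$ are at Euclidean distance greater than $|J|$ from $J$. We put $m(J)=b^{-1/2}$ if $J$ is wild, and $m(J)=1$ otherwise.
\end{definition}

\begin{lemma}\label{lem_step}
Put $\delta_1=\delta_0/(1+6p)$. Let $I_1,\dots,I_p$ be intervals of the same level, let $\delta\leq\delta_1|I_1|$, and let $w$ be a non-negative function on their children. Then
$$
\sum_{(J_1,\dots,J_p)}\ \prod_{j=1}^pm(J_j)w(J_j)\leq C_p\prod_{j=1}^p\Bigl(\sum_{J\text{ child of }I_j}w(J)^2\Bigr)^{1/2},
$$
where the sum on the left is over the $\delta$-resonant tuples in which each $J_j$ is a child of $I_j$. The constant $C_p$ depends only on $p$.
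\end{lemma}

\begin{proof}
Put $\sigma_j=\sigma_{I_j}$. For each tuple in the sum, choose resonant points $\sigma_jy_j\in J_j$ with coefficients $\kappa_j$, and consider the functional
$$
\Phi(\phi)=\sum_{j=1}^p\kappa_jV_{\phi|\sigma_j}(y_j).
$$
By \eqref{Vscale}, it lies within distance $\delta_1$, in the dual norm, of an element $e$ of a fixed subspace of dimension at most $3p$. Among the finitely many elements $e$ so obtained, choose a basis $e_1,\dots,e_n$ of their span whose determinant has the largest absolute value. Let $\Phi_1,\dots,\Phi_n$ be the corresponding functionals. By Cramer's rule, every $e$ equals $\sum\alpha_le_l$ with $|\alpha_l|\leq1$. Since $n\leq3p$, we get
$$
\Bigl\|\Phi-\sum_{l=1}^n\alpha_l\Phi_l\Bigr\|\leq\delta_0 .
$$
After adding zero terms, this is a relation of the form \eqref{relation}. In it, all the $\sigma_k$, and the $y_k$ with $k>p$, are the same for every tuple.

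\vskip .10in
Call a child of $I_j$ \emph{pinned} if it can occur in case (i) of Lemma \ref{lem_cancel}, or if $I_j$ is thin and the child is not wild. Each $I_j$ has $O_p(1)$ pinned children. By the lemma, for every $j\leq p$, either $J_j$ is pinned, or $J_j$ is wild, or $k\to j$ for some $k$ which has a partner.

\vskip .10in
If $J_k$ is given and $k\to j$, there are at most $5p+8$ possibilities for $J_j$. Indeed, the set of $y\in\sigma_k^{-1}J_k$ with $\tau_{jk}'(y)\leq5p$ consists of at most two intervals, and their images under $\tau_{jk}$ are intervals of total length at most $5p/b$.

\vskip .10in
For each tuple, choose a maximal family of disjoint pairs of partners. There are $O_p(1)$ possible families, so we may fix one. By maximality, an index which has a partner is either matched or the partner of a matched index. Hence, for an unmatched index $j$, either $J_j$ is pinned, or $J_j$ is wild, or $j$ is reached from a matched index by at most two arrows. Once the intervals of the matched indices are given, $J_j$ is therefore wild or belongs to a known set of $O_p(1)$ children. Write $W_j$ for the $j$-th factor on the right hand side of the asserted inequality. The sum of $m(J_j)w(J_j)$ over the wild children is at most $W_j$ by the Cauchy--Schwarz inequality, and the sum over the known set is $O_p(W_j)$.

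\vskip .10in
It remains to sum over the matched pairs $\{k,l\}$. Each of $J_k$ and $J_l$ leaves at most $5p+8$ possibilities for the other. By the Cauchy--Schwarz inequality, the sum of $w(J_k)w(J_l)$ is at most $(5p+8)W_kW_l$. Multiplying these bounds proves the lemma.
\end{proof}

The separation hypothesis enters only through the next lemma.

\begin{lemma}\label{lem_wild}
Let $0<\eps\leq1$, and let $M$ be $L$-separated with $L\geq4\eps^{-1}(L_0+2)\log b$. Put $D=L_0/2+2+|\log\sys(M)|$. Then a chain $I_0\supset I_1\supset\dots\supset I_s$, with $I_l$ of level $l$, contains at most $2D+\eps s$ wild intervals.
\end{lemma}

\begin{proof}
Let $y\in I_s$ and $z_l=y+ib^{-l}$, so that $d(z_l,\sigma_{I_l}i)\leq1$. An element $\gamma$ with translation length $\ell$ and axis $A$ satisfies
$$
\sinh\bigl(d(z,\gamma z)/2\bigr)=\cosh\bigl(d(z,A)\bigr)\sinh(\ell/2).
$$
If $I_l$ is thin, it follows that $A_{I_l}$ is the axis of an element of translation length less than $L_0\leq L$, and that $d(z_l,A_{I_l})\leq D$.

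\vskip .10in
Fix an axis $A$ which occurs in the chain, and let $k$ be the last level at which it occurs. There is a point $z\in A$ with $d(z,z_k)\leq D$, and then $|z-y|\leq e^Db^{-k}$. One endpoint of $A$ is within $\Im(z)$ of $\Re(z)$, hence within $2e^Db^{-k}$ of $y$. If $A_{I_l}=A$ and $I_{l+1}$ is wild, we must have $2e^Db^{-k}>b^{-l-1}$, so that $0\leq k-l<D+2$. Each axis thus accounts for at most $D+3\leq2D$ wild intervals.

\vskip .10in
Distinct axes are at distance at least $R=L(1+|\log\sys(M)|)$, and $R\geq4\eps^{-1}D\log b$. Since $d(z_k,z_l)=|k-l|\log b$, their last levels differ by at least $(R-2D)/\log b\geq2D/\eps$. Hence at most $1+\eps s/(2D)$ axes occur, and the assertion follows.
\end{proof}

\begin{proposition}\label{prop_res}
Let $p\geq2$ be even and $0<\eps\leq1$. There are $b\geq3$, $L>0$, and $\delta_1>0$ with the following property. Let $M=\Gamma\backslash\mathbb H$ be $L$-separated, let $B=b^s$, and let $w$ be a non-negative function on the intervals of level $s$. Then
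$$
\sum_{(J_1,\dots,J_p)}\ \prod_{j=1}^pw(J_j)\ll B^{\eps p}\Bigl(\sum_Jw(J)^2\Bigr)^{p/2},
$$
where the sum on the left is over the $(\delta_1/B)$-resonant tuples of level $s$. The implied constant depends only on $p$, $\eps$, and an upper bound for $|\log\sys(M)|$.
\end{proposition}

\begin{proof}
Since $C_p$ does not depend on $b$, we can choose $b$ with $C_p\leq b^{\eps p/2}$. This determines $L_0$ and $\delta_1$, and we take $L$ as in Lemma \ref{lem_wild}. For an interval $I$ of level at most $s$, let $w(I)^2$ be the sum of $w(J)^2$ over the intervals $J\subset I$ of level $s$. Let $m^*(I)$ be the product of $m(I')$ over all intervals $I'\supseteq I$, and let $\Sigma_l$ be the sum of $\prod_jm^*(I_j)w(I_j)$ over the $(\delta_1/B)$-resonant tuples of level $l$.

\vskip .10in
The parents of a resonant tuple form a resonant tuple. Lemma \ref{lem_step} therefore gives $\Sigma_{l+1}\leq C_p\Sigma_l$, whence $\Sigma_s\leq B^{\eps p/2}w([0,1))^p$. By Lemma \ref{lem_wild}, every interval $J$ of level $s$ has $m^*(J)\geq b^{-D}B^{-\eps/2}$. This proves the assertion, with implied constant $b^{pD}$.
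\end{proof}

\section{The deformation of a long horocycle}

We next compute how the points $xu_ya_T$ move when the surface and the base point vary. We fix a chart $\Omega$, on which all implied constants may depend.

\begin{definition}
An \emph{automorphic family} is a $C^1$-function $F(\theta,\sigma)$ on $\Omega\times G$ which is left $\Gamma_\theta$-invariant in $\sigma$, and for which
$$
\|F\|_*:=\sup_{\Omega\times G}\bigl(|F|+|\nabla_\sigma F|+\|\sigma\|^{-2}|\nabla_\theta F|\bigr)
$$
is finite. Here, $\nabla_\sigma$ is formed with left-invariant derivatives.
\end{definition}

\begin{lemma}\label{lem_family}
\begin{enumerate}
\item[(i)] If $\varphi\in C^1(G)$ is supported in a fixed compact set, then $\mathcal P\varphi(\theta,\sigma):=\sum_{\gamma\in\Gamma_\theta}\varphi(\gamma^{-1}\sigma)$ is an automorphic family, and $\|\mathcal P\varphi\|_*\ll\|\varphi\|_{C^1}$.
\item[(ii)] If $F$ is an automorphic family, then so is $\psi*F$, and $\|\psi*F\|_*\ll\|F\|_*$.
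\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part (i):} At each point only $O(1)$ terms contribute, and for these $\|\gamma\|\asymp\|\sigma\|$. It therefore suffices to show that $\Ad(\gamma^{-1})c_\xi(\gamma)\ll\|\gamma\|^2|\xi|$. Choose $\gamma_0=1,\gamma_1,\dots,\gamma_r=\gamma$ in $\Gamma_\theta$ such that $\gamma_ji$ is at bounded distance from the point at distance $j$ from $i$ on the geodesic ray towards $\gamma i$. The steps $s_j=\gamma_{j-1}^{-1}\gamma_j$ come from a fixed finite subset of the surface group. The cocycle relation gives
$$
\Ad(\gamma^{-1})c_\xi(\gamma)=\sum_{j=1}^r\Ad(\gamma^{-1}\gamma_{j-1})c_\xi(s_j)\ll\sum_{j=1}^re^{r-j}|\xi|\ll\|\gamma\|^2|\xi| .
$$

\emph{Part (ii):} This follows from $\|\Ad(u_s)\|\ll1+s^2$, from $\|\sigma u_s\|^2\ll(1+s^2)\|\sigma\|^2$, and from the rapid decay of $\psi$.
\end{proof}

Let $\theta$, $h$, and $\Gamma=h^{-1}\Gamma_\theta h$ be as in subsection \ref{2.4}. For $y\in[0,1]$, we define a linear form in $v=(\xi,Y)\in\mathbb R^{6g-6}\times\mathfrak g$ by
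\begin{equation}\label{ell}
\ell_y(v):=Y(y)-P_\xi(y)-V_{\phi_\xi}(y).
\end{equation}

\begin{proposition}\label{prop_slide}
Let $F$ be an automorphic family, let $T\geq3$ and $y\in[0,1]$, and suppose that $|v|\leq T^{-19/20}$ and $\theta+\xi\in\Omega$. Then, uniformly for $\theta\in\Omega$ and for $h$ in a compact set,
$$
F\bigl(\theta+\xi,\,he^Yu_ya_T\bigr)=F\bigl(\theta,\,hu_ya_Tu_{T\ell_y(v)}\bigr)+O\bigl(T^{-2/3}\|F\|_*\bigr).
$$
\end{proposition}

\begin{proof}
Conjugating the family by $h$, we may assume that $h=1$. Put $q=u_ya_T$, $r=\lceil\log T\rceil$, and $T_j=T^{j/r}$. Choose $\gamma_0=1,\gamma_1,\dots,\gamma_r=\gamma$ in $\Gamma$ with $\gamma_j=u_ya_{T_j}k_j$, where the $k_j\in G$ are bounded. The steps $s_j=\gamma_{j-1}^{-1}\gamma_j$ come from a fixed finite set, so $s_j^\xi=e^{Z_j}s_j$ with $Z_j=c_\xi(s_j)+O(|\xi|^2)$. Multiplying these identities, we get
\begin{equation}\label{product}
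(\gamma^\xi)^{-1}e^Yq=k_r^{-1}\,e^{-X_r}\cdots e^{-X_1}e^{X_0},
\end{equation}
where
$$
X_0=\Ad(q^{-1})Y,\qquad X_j=\Ad(q^{-1}\gamma_{j-1})Z_j=\Ad\bigl(a_{T/T_{j-1}}^{-1}k_{j-1}\bigr)Z_j\quad(j\geq1).
$$

Let $t_j$ be the constant coefficient of the polynomial $X_j$. By \eqref{Ad}, the other coefficients of $X_j$ are $O(|v|)$, while $t_0=TY(y)$ and $t_j\ll|v|T/T_{j-1}$ for $j\geq1$. In particular, $\sum|t_j|\ll T|v|\leq T^{1/20}$. For $s\ll T^{1/20}$ we have $\|\Ad(u_s)\|\ll T^{1/10}$. Variation of constants therefore gives
\begin{equation}\label{unip}
e^{-X_r}\cdots e^{-X_1}e^{X_0}=u_t\exp\bigl(O(rT^{1/10}|v|)\bigr),\qquad t=t_0-\sum_{j=1}^rt_j .
\end{equation}

By the cocycle relation and \eqref{Ad},
$$
\sum_{j=1}^rt_j=T\,c_\xi(\gamma)(y)+O(T|\xi|^2).
$$
We evaluate this by \eqref{ES} and \eqref{ESbounds}. As $\gamma i$ is at bounded hyperbolic distance from $y+i/T$, the first term in \eqref{ES} equals $V_{\phi_\xi}(y)+O(|\xi|/T)$. Moreover, $T(\Ad(\gamma)P_\xi)(y)$ is the constant coefficient of $\Ad(k_r)P_\xi$, which is $O(|\xi|)$. Hence
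$$
t=T\ell_y(v)+O(T^{-9/10}).
$$

By \eqref{product}, \eqref{unip}, and automorphy, we now have
$$
F(\theta+\xi,e^Yq)=F\bigl(\theta+\xi,k_r^{-1}u_{T\ell_y(v)}\bigr)+O\bigl(T^{-2/3}\|F\|_*\bigr).
$$
The group element on the right has norm $O(T^{1/20})$, so replacing $\theta+\xi$ by $\theta$ there costs $O(T^{1/10}|\xi|\,\|F\|_*)$. Since $k_r^{-1}=\gamma^{-1}q$, a second use of automorphy finishes the proof.
\end{proof}

\section{The moments of a horocycle integral}

We now combine the two preceding sections. We fix $p$ and $\eps$, we take $b$, $L$, and $\delta_1$ from Proposition \ref{prop_res}, and we assume that all surfaces in $\overline\Omega$ are $L$-separated. Let $F=\psi*F_0$, where $F_0$ is an automorphic family with $\|F_0\|_*\leq1$. For a finite complex measure $\nu$ and a ball $U\subset\Omega$, we put
$$
S_\nu(\theta,\sigma):=\int F(\theta,\sigma u_t)\,d\nu(t),\qquad
\|S_\nu\|_{p,U}:=\Bigl(\int_U\int_{\Gamma_\theta\backslash G}|S_\nu(\theta,\sigma)|^p\,d\sigma\,d\theta\Bigr)^{1/p}.
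$$
This norm is unchanged by right translation in $\sigma$.

\begin{proposition}\label{prop_dec}
Let $U\Subset U'\subset\Omega$ be balls, let $B=b^s$ with $s\geq1$, and let $T=B^j$ with $j\geq40$. Let $\nu$ be carried by an interval $[k,k+T)$ with $k\in\mathbb Z$, and let $\nu_J$ be its restriction to $k+TJ$, where $J$ runs over the intervals of level $s$. Then
$$
\|S_\nu\|_{p,U}\ll B^\eps\Bigl(\sum_J\|S_{\nu_J}\|_{p,U'}^2\Bigr)^{1/2}+\|\nu\|_1,
$$
with an implied constant which is independent of $s$, $j$, $\nu$, and $F_0$.
\end{proposition}

\begin{proof}
By translation invariance we may take $k=0$. We may also assume that $T$ is large, since otherwise the last term dominates. Choose a compact set $K\subset G$ which maps onto $\Gamma_\theta\backslash G$ for every $\theta\in\Omega$. Put $\mathcal D=\overline U\times K$, and choose compact sets $\mathcal D'$ and $\mathcal D''$ in $U'\times G$ such that each of $\mathcal D$, $\mathcal D'$ lies in the interior of the next. For a function $S$ on $\Omega\times G$ and for $v=(\xi,Y)$, write
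$$
S^v(\theta,h):=S(\theta+\xi,he^Ya_T).
$$
The map $(\theta,h)\mapsto(\theta+\xi,he^Y)$ preserves measure. Therefore, if $|v|\leq T^{-19/20}$, we have
\begin{equation}\label{sandwich}
\|S_\nu\|_{p,U}\leq\|S_\nu^v\|_{L^p(\mathcal D')},\qquad\|S_{\nu_J}^v\|_{L^p(\mathcal D')}\ll\|S_{\nu_J}\|_{p,U'}.
\end{equation}

Fix $(\theta,h)\in\mathcal D'$. For all $v$, we define
$$
R_J(v):=\int F\bigl(\theta,\,hu_{t/T}\,a_T\,u_{T\ell_{t/T}(v)}\bigr)\,d\nu_J(t).
$$
We have $R_J(v)\ll|\nu_J|(\mathbb R)$ for all $v$, and Proposition \ref{prop_slide} gives
\begin{equation}\label{model}
S_{\nu_J}^v(\theta,h)=R_J(v)+O\bigl(T^{-2/3}|\nu_J|(\mathbb R)\bigr)\qquad(|v|\leq T^{-19/20}).
\end{equation}
Fix a non-negative Schwartz function $W$ on $\mathbb R^{6g-6}\times\mathfrak g$, of integral one, whose Fourier transform is supported in the unit ball. Let $\mu$ be the probability measure with density proportional to $W(Tv/(C_0B))$, where $C_0$ is a large constant.

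\vskip .10in
Since $F=\psi*F_0$, for any $\sigma$ the bounded function $v\mapsto F(\theta,\sigma u_{T\ell_y(v)})$ has its Fourier transform supported in the set $\{\kappa T\ell_y:1/2\leq|\kappa|\leq2\}$. The same is true of its complex conjugate. The $\mu$-integral of a product of $p$ such functions, attached to points $y_1,\dots,y_p$, thus vanishes unless
$$
\Bigl\|\sum_{n=1}^p\kappa_n\ell_{y_n}\Bigr\|\leq\frac1{C_0B}
$$
for some $\kappa_n$ with $1/2\leq|\kappa_n|\leq2$. We evaluate this linear form at $v=(\xi,P_\xi)$ and use \eqref{ell} and \eqref{ESbounds}. If $C_0$ is large enough, it follows that $(y_1,\dots,y_p)$ is $(\delta_1/B)$-resonant for the group $h^{-1}\Gamma_\theta h$.

\vskip .10in
Consequently, when we expand the $p$-th power of $|\sum_JR_J|$ and integrate against $\mu$, only resonant tuples of intervals contribute. We bound each of their contributions by H\"older's inequality, and we apply Proposition \ref{prop_res} with $w(J)=\|R_J\|_{L^p(\mu)}$. This yields
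\begin{equation}\label{decoupling}
\Bigl\|\sum_JR_J\Bigr\|_{L^p(\mu)}\ll B^\eps\Bigl(\sum_J\|R_J\|_{L^p(\mu)}^2\Bigr)^{1/2}.
\end{equation}

Let $\mu'$ be the restriction of $\mu$ to $|v|\leq T^{-19/20}$. Since $B\leq T^{1/40}$, its total mass is $1-O(T^{-p})$. Combining \eqref{model} and \eqref{decoupling}, we get
$$
\|S_\nu^v(\theta,h)\|_{L^p(\mu')}\ll B^\eps\Bigl(\sum_J\|S_{\nu_J}^v(\theta,h)\|_{L^p(\mu')}^2\Bigr)^{1/2}+B^\eps T^{-2/3}|\nu|(\mathbb R).
$$
The last term is $O(\|\nu\|_1)$. We take the norm of both sides in $L^p(\mathcal D')$ and use the triangle inequality in $L^{p/2}(\mathcal D')$. The assertion then follows from Fubini's theorem and \eqref{sandwich}.
\end{proof}

\begin{theorem}\label{thm_moment}
Let $U\Subset\Omega$ be a ball, and let $\nu$ be carried by $[0,T]$ with $T\geq1$. Then
$$
\|S_\nu\|_{p,U}\ll T^{21\eps}\|\nu\|_1,
$$
with an implied constant which is independent of $T$, $\nu$, and $F_0$.
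\end{theorem}

\begin{proof}
Put $n=\lceil1/\eps\rceil$, and let $B$ be the least power of $b$ with $B^{n+40}>T$. We apply Proposition \ref{prop_dec} for $j=n+40,n+39,\dots,41$ in turn, along a fixed increasing chain of balls in $\Omega$. At each stage the intervals have integer endpoints, so the squares of the norms $\|\cdot\|_1$ of the pieces of $\nu$ add up to $\|\nu\|_1^2$. The final pieces $\nu'$ are carried by intervals of length $B^{40}$, and for these we use the trivial bound $S_{\nu'}\ll B^{20}\|\nu'\|_1$. Altogether, $\|S_\nu\|_{p,U}\ll B^{n\eps+20}\|\nu\|_1$. As $B\ll T^{1/(n+40)}$, this is the asserted bound.
\end{proof}

Since $p$ is arbitrary, we can pass to a supremum over all base points and all test functions. We put
$$
\mathcal M_\theta(\nu):=\sup\Bigl\{\Bigl|\int(\psi*f)(xu_t)\,d\nu(t)\Bigr|\ :\ x\in\Gamma_\theta\backslash G,\ \|f\|_{C^5}\leq1\Bigr\}.
$$

\begin{corollary}\label{cor_max}
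For every $\eps\in(0,1]$ there is $L$ with the following property. Let $\Omega$ be a chart, in any genus, whose closure consists of $L$-separated surfaces, and let $U\Subset\Omega$ be a ball. If $\nu$ is carried by $[0,T]$ with $T\geq1$, then
$$
\mathcal M_\theta(\nu)\leq T^\eps\|\nu\|_1
$$
for all $\theta\in U$ outside a set of measure $O(T^{-2})$. The implied constant is independent of $\nu$ and $T$.
\end{corollary}

\begin{proof}
We apply Theorem \ref{thm_moment} with an even integer $p\geq22/\eps$, and with $\eps/42$ in place of $\eps$. We have $\nabla_\sigma S_\nu\ll T^2|\nu|(\mathbb R)\ll T^3\|\nu\|_1$. Averaging over a ball of radius $T^{-3}$ in $\Gamma_\theta\backslash G$, we get
$$
\sup_\sigma|S_\nu(\theta,\sigma)|\ll\|\nu\|_1+T^{9/p}\|S_\nu(\theta,\cdot)\|_{L^p(\Gamma_\theta\backslash G)}.
$$
For an arbitrary automorphic family $F_0$, it follows that
\begin{equation}\label{supbound}
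\Bigl\|\sup_\sigma\Bigl|\int(\psi*F_0)(\theta,\sigma u_t)\,d\nu(t)\Bigr|\,\Bigr\|_{L^p(U)}\ll T^{\eps/2+9/p}\|F_0\|_*\|\nu\|_1 .
\end{equation}

Choose a non-negative $\varphi\in C_c^\infty(G)$ with $\mathcal P\varphi\geq1$ on $\Omega\times G$. Since $G$ is diffeomorphic to $\mathbb R^2\times S^1$, a neighborhood of the support of $\varphi$ embeds in a three-dimensional torus. We denote the characters of this torus by $e_k$, where $k\in\mathbb Z^3$. Given $\theta$ and $f$ with $\|f\|_{C^5}\leq1$, we multiply $f/\mathcal P\varphi$ by a fixed cut-off function which equals one on the support of $\varphi$, and we expand the product in a Fourier series. This gives
$$
f=\mathcal P\bigl(\varphi f/\mathcal P\varphi\bigr)=\sum_{k\in\mathbb Z^3}\alpha_k\,\mathcal P(\varphi e_k)(\theta,\cdot),\qquad\alpha_k\ll(1+|k|)^{-5}.
$$
By Lemma \ref{lem_family}, we have $\|\mathcal P(\varphi e_k)\|_*\ll1+|k|$. We sum \eqref{supbound} over these families with the weights $(1+|k|)^{-5}$. It follows that $\mathcal M_\theta(\nu)$ is majorized by a function whose norm in $L^p(U)$ is $O(T^{\eps/2+9/p}\|\nu\|_1)$. By Chebyshev's inequality, the exceptional set has measure $O(T^{9-\eps p/2})=O(T^{-2})$.
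\end{proof}

\section{The equidistribution of singular measures}

Corollary \ref{cor_max} controls the part of a function which oscillates with frequency of order one along the horocycles. The geodesic flow reduces all other frequencies to this case. We put $\tilde\psi=\chi_{1/2}-\chi_4$. Its Fourier transform vanishes near zero and equals one on the support of $\hat\psi$.

\begin{lemma}\label{lem_fH}
Let $f\in C^{10}(X)$ have mean zero. For $H>0$, put $f_H(x)=\int\tilde\psi(s)f(xu_sa_H)\,ds$.
\begin{enumerate}
\item[(i)] We have $(\psi_H*f)(xa_Hu_t)=(\psi*f_H)(xu_{t/H})$.
\item[(ii)] We have $\|f_H\|_{C^5}\ll_{M,\eps}H^{-\beta+\eps}\|f\|_{C^{10}}$ for $H\geq1$, and $\|f_H\|_{C^5}\ll\|f\|_{C^{10}}$ for $H\leq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{Part (i):} The convolution of $\psi$ and $\tilde\psi$ equals $\psi$. Hence
$$
(\psi*f_H)(x)=\int\psi(s)f(xa_Hu_{Hs})\,ds=(\psi_H*f)(xa_H),
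$$
and we replace $x$ by $xu_{t/H}$.

\vskip .10in
\emph{Part (ii):} We differentiate $f_H$ along $P\in\mathfrak g$ by means of \eqref{Ad}. The term $HP(s)$ acts on $f(xu_sa_H)$ as $P(s)\,d/ds$, and we remove it by an integration by parts. The remaining two terms have coefficients $P'(s)$ and $P''(s)/(2H)$. By iteration, every derivative of $f_H$ of order at most five is a linear combination, with coefficients $O(1+H^{-5})$, of finitely many integrals
$$
\int\eta(s)f_1(xa_Hu_{Hs})\,ds .
$$
Here $f_1$ is a derivative of $f$ of order at most five, and so has mean zero. The Schwartz function $\eta$ is independent of $H$, and its Fourier transform vanishes near zero. For $H\geq1$, we apply \eqref{burger}. For $H\leq1$, we use that all moments of $\eta$ vanish; by Taylor's formula, the integral is then $O(H^5\|f\|_{C^{10}})$.
\end{proof}

\begin{theorem}\label{thm_main}
For every $\eps>0$ there is $L=L(\eps)$ with the following property. Let $\nu_1,\nu_2,\dots$ be finite complex Borel measures, with $\nu_n$ carried by $[0,n]$. Then, in each genus, for almost every $L$-separated surface $M$ there is a constant $C$ such that
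$$
\Bigl|\int f(xu_t)\,d\nu_n(t)\Bigr|\leq C\,n^\eps\,\|f\|_{C^{10}}\max_{1\leq H\leq n}H^{-\beta(M)}\|\nu_n\|_H
$$
for all $n\geq1$, all $x\in X$, and all $f\in C^{10}(X)$ of mean zero.
\end{theorem}

\begin{proof}
We may assume that $\eps\leq1$, and we take $L$ from Corollary \ref{cor_max} for $\eps/4$. The set of $L$-separated surfaces is covered by countably many balls $U$ as in that corollary, so it suffices to consider one of them.

\vskip .10in
Let $H$ be a power of two with $1/n\leq H\leq n$, and let $\nu_n^H$ be the image of $\nu_n$ under $t\mapsto t/H$. This measure is carried by $[0,n^2]$, and $\|\nu_n^H\|_1=\|\nu_n\|_H$. For each $n$ there are $O(\log2n)$ values of $H$. By Corollary \ref{cor_max} and the Borel--Cantelli lemma, almost every $\theta\in U$ therefore satisfies
\begin{equation}\label{BC}
\mathcal M_\theta(\nu_n^H)\ll_\theta n^{\eps/2}\|\nu_n\|_H
\end{equation}
for all such $n$ and $H$.

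\vskip .10in
Fix such a $\theta$, and let $\|f\|_{C^{10}}\leq1$. Denote the maximum in the statement by $E_n$, and let $H_1$ be the largest power of two which does not exceed $n$. Since $\psi_H=\chi_H-\chi_{2H}$, we have
$$
f=\bigl(f-\chi_{1/H_1}*f\bigr)+\sum_{1/H_1\leq H<H_1}\psi_H*f+\chi_{H_1}*f,
$$
where $H$ runs over powers of two. The first term is $O(1/n)$ pointwise, so it contributes $O(\|\nu_n\|_1)=O(E_n)$. The last term is $O(n^{-\beta+\eps})$ by \eqref{burger}. As $|\nu_n|(\mathbb R)\ll\|\nu_n\|_n$, it contributes $O(n^\eps E_n)$.

\vskip .10in
By part (i) of Lemma \ref{lem_fH}, the term $\psi_H*f$ contributes at most $\mathcal M_\theta(\nu_n^H)\|f_H\|_{C^5}$. By \eqref{BC} and part (ii) of the lemma, this is $O(n^{3\eps/4}E_n)$; for $H\leq1$ we use here that $\|\nu_n\|_H\leq\|\nu_n\|_1$. Summing over $H$ gives the theorem.
\end{proof}

We can now prove the result announced in the introduction.

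\begin{theorem}\label{thm_frostman}
Let $0<\alpha\leq1$ and $\eps>0$. Let $\nu$ be a Borel probability measure on $[0,1]$ with $\nu(I)\ll|I|^\alpha$ for all intervals $I$.
\begin{enumerate}
\item[(i)] For almost every $L(\eps)$-separated surface $M$, and in particular for almost every $M$ with $\sys(M)>L(\eps)$, there is a constant $C$ such that
$$
\Bigl|\int f(xu_ya_T)\,d\nu(y)\Bigr|\leq C\,T^{-\min(\alpha/2,\,\beta(M))+\eps}\,\|f\|_{C^{10}}
$$
for all $T\geq1$, all $x\in X$, and all $f\in C^{10}(X)$ of mean zero.
\item[(ii)] The bound \eqref{mainbound} holds for all surfaces of genus $g$ outside a set whose Weil--Petersson probability tends to zero as $g\to\infty$. The convergence is uniform in $\nu$ and $\alpha$.
\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Part (i):} Let $\nu_n$ be the image of $\nu$ under $y\mapsto ny$. Every interval of length $H$ has $\nu_n$-measure $O((H/n)^\alpha)$, so $\|\nu_n\|_H\ll(H/n)^{\alpha/2}$. The maximum in Theorem \ref{thm_main} is therefore $O(n^{-\min(\alpha/2,\beta)})$. Given $T$, put $n=\lfloor T\rfloor$ and $f_1(x)=f(xa_{T/n})$. Then $f_1$ has mean zero, $\|f_1\|_{C^{10}}\ll\|f\|_{C^{10}}$, and
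$$
\int f(xu_ya_T)\,d\nu(y)=\int f_1(xa_nu_t)\,d\nu_n(t).
$$
The assertion now follows from Theorem \ref{thm_main}.

\vskip .10in
\emph{Part (ii):} We apply part (i) and \eqref{WP}, both with $\eps/2$ in place of $\eps$. The event in \eqref{WP} does not depend on $\nu$.
\end{proof}

\begin{corollary}\label{cor_sparse}
Let $A\geq1$ and $\eps>0$. Let $1\leq t_1<t_2<\cdots$ be real numbers with $t_{k+1}-t_k\geq1$ and $t_k\ll k^A$, and let $c_k$ be complex numbers with $|c_k|\leq1$. For almost every $L(\eps/A)$-separated surface $M$, there is a constant $C$ such that
$$
\Bigl|\sum_{k\leq N}c_kf(xu_{t_k})\Bigr|\leq C\,N^{1-\beta(M)+\eps}\,\|f\|_{C^{10}}
$$
for all $N\geq1$, all $x\in X$, and all $f\in C^{10}(X)$ of mean zero. With Weil--Petersson probability tending to one as $g\to\infty$, the bound holds with the exponent $1/2+2\eps$.
\end{corollary}

\begin{proof}
We apply Theorem \ref{thm_main} to the measures $\nu_n=\sum_{t_k\leq n}c_k\delta_{t_k}$. For $n=\lceil t_N\rceil\ll N^A$, the measure $\nu_n$ consists of exactly the first $N$ terms. For $H\geq1$, we have $\|\nu_n\|_H^2\leq N\min(2H,N)$. Since $\beta\leq1/2$, the maximum in the theorem is $O(N^{1-\beta})$. The last assertion follows from \eqref{WP}.
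\end{proof}

\begin{remark}\label{rem_sharp}
The exponent $\alpha/2$ is optimal. Suppose that the support of $\nu$ has Hausdorff dimension $\alpha<1$. Suppose also that, on some surface and for some non-zero continuous $f$ of mean zero, the averages \eqref{translates} are $O(T^{-\alpha'/2})$ uniformly in $x$, where $\alpha'>\alpha$. Let $\varrho$ be the spectral measure of $f$ for the horocycle flow; by ergodicity, it has no atom at zero. Taking the mean square over $x$, we get
$$
\int|\hat\nu(T\kappa)|^2\,d\varrho(\kappa)\ll T^{-\alpha'} .
$$
Choose $s$ with $\alpha<s<\min(\alpha',1)$. By Fubini's theorem, there is $\kappa\neq0$ for which
$$
\int_1^\infty T^{s-1}|\hat\nu(T\kappa)|^2\,dT<\infty .
$$
Thus $\nu$ has finite $s$-energy, and its support has dimension at least $s$ (see \cite{Ma95}, Chapters 8 and 12). This is a contradiction.
\end{remark}

\begin{remark}\label{rem_ae}
No single surface can serve for all measures of positive dimension. Given $M$, take an embedded pair of pants with geodesic boundary. Its fundamental group is a convex cocompact subgroup of $\Gamma$, and its limit set carries a measure of positive Frostman exponent, see \cite{Su79}. Choose $h\in G$ such that $h^{-1}$ maps the limit set into $[0,1]$, and let $\nu$ be the transported measure. For $y$ in the support of $\nu$, the distance from $h(y+i/T)$ to the convex hull of the limit set tends to zero as $T\to\infty$. For $x=\Gamma h$, every limit of the translates of $\nu$ therefore lies over the pair of pants, and equidistribution fails.
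\end{remark}

\end{document}
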